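# A necessary and sufficient condition for uniqueness of large solutions of $\partial_tu-\Delta u+u^q=0$ and $-\Delta u+u^q=0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q>1$ and let $\Omega$ be an arbitrary proper open subset of $\mathbb R^N$, $N\ge2$. We determine exactly when the solution of $\partial_tu-\Delta u+u^q=0$ with given initial data and infinite lateral values is unique, and we do the same for the stationary equation. When a solution exists, it is unique if and only if, in every ball, the Wiener-regular boundary points have the same $C_{2,q'}$ capacity as the whole boundary. Otherwise there is a continuum of solutions. In particular, on every open set that is regular for the classical Dirichlet problem, there is exactly one solution for every $q>1$.

## 1. Introduction

Throughout, $N\ge2$, $q>1$, $p=q'=q/(q-1)$, and $\Omega$ is open with $\emptyset\neq\Omega\ne\mathbb R^N$. We put $F=\mathbb R^N\setminus\Omega$ and $Q=\Omega\times(0,\infty)$. Solutions are nonnegative and classical. For $0\le f\in L^1_{loc}(\Omega)$ we consider

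$$
\begin{cases}\partial_tu-\Delta u+u^q=0&\text{in }Q,\\ u(\cdot,t)\to f&\text{in }L^1_{loc}(\Omega)\text{ as }t\to0,\\ u(x,t)\to\infty&\text{as }(x,t)\to(y,s),\text{ for all }(y,s)\in\partial\Omega\times(0,\infty),\end{cases}\tag{$P_f$}
$$

and the stationary problem

$$
-\Delta u+u^q=0\ \text{ in }\Omega,\qquad u(x)\to\infty\ \text{ as }x\to y,\text{ for all }y\in\partial\Omega.\tag{$E$}
$$

Their solutions are called *large*. No condition is imposed at infinity. We call $q$ *subcritical* if $(N-2)q<N$, that is $2p>N$, and *supercritical* otherwise. We write $\operatorname{Cap}$ for the Bessel capacity $C_{2,p}$, and "q.e." always refers to this capacity. The words *polar*, *thin* and *regular* have their classical meaning for the Laplacian.

### Previous results

**Existence for $(E)$.** Solutions always exist for subcritical $q$. For bounded domains with $N\ge3$, Dhersin and Le Gall [DL] ($q=2$) and Labutin [L] (all $q$) proved that $(E)$ is solvable if and only if

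$$
\int_0^1\frac{\operatorname{Cap}(F\cap B(y,r))}{r^{N-2}}\,\frac{dr}r=\infty\quad\text{for all }y\in\partial\Omega.\tag{1.1}
$$

**Uniqueness for $(E)$.** In bounded domains, each of the following conditions is known to be sufficient.

* $\partial\Omega$ is locally a continuous graph (Marcus and Véron [MV1]).
* $q$ is subcritical and $\partial\Omega=\partial(\overline\Omega^{\,c})$ (Véron [V1]).
* $q$ is supercritical and, in the $C_{2,p}$-fine topology, $F$ is q.e. equal to the closure of its interior (Marcus and Véron [MV3]).

A further condition of the last kind, allowing approximation in capacity, is given in [MV4]. That paper notes that necessary and sufficient conditions are not known. All these conditions concern the exterior of $\Omega$, and they already fail for a ball with a slit. The papers [DKS], [LMV] and [K] give sufficient conditions for more general operators or nonlinearities.

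**The parabolic problem.** Al Sayed and Véron [AV] studied $(P_f)$ in bounded domains. For subcritical $q$ they proved existence, and uniqueness if $\partial\Omega=\partial(\overline\Omega^{\,c})$ (their Theorem A). For all $q$ they proved uniqueness if $\partial\Omega$ is locally a continuous graph (their Theorem B). They conjectured that (1.1) characterizes existence. For infinite initial data and $\partial\Omega=\partial(\overline\Omega^{\,c})$, Véron [V2] related parabolic to elliptic uniqueness. Nguyen and Véron [NV] gave one necessary and one sufficient condition for existence in non-cylindrical domains.

### New results

Let $R$ be the set of regular boundary points, that is, the points of $\partial\Omega$ at which $F$ is not thin. Our condition is

$$
\operatorname{Cap}(R\cap B)=\operatorname{Cap}(\partial\Omega\cap B)\quad\text{for every open ball }B.\tag{U}
$$

**Theorem 1.** *Let $0\le f\in L^1_{loc}(\Omega)$.*

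*(a) $(P_f)$ is solvable if and only if $(E)$ is solvable.*

*(b) If* (U) *holds, each of $(P_f)$ and $(E)$ has at most one solution.*

*(c) If* (U) *fails and the problems are solvable, each has a continuum of solutions.*

Parts (b) and (c) are the main result. Part (a) is much easier; together with Labutin's theorem it confirms the conjecture of [AV].

The proof rests on two results about the stationary equation. Let $\overline U$ be its maximal solution in $\Omega$, and let $\underline U$ be the supremum of its bounded solutions in $\Omega$. For $A\subset\mathbb R^N$ put $A^\sharp=\overline A$ if $2p>N$, and otherwise

$$
A^\sharp=\Big\{y:\int_0^1\Big(\frac{\operatorname{Cap}(A\cap B(y,r))}{r^{N-2p}}\Big)^{q-1}\frac{dr}r=\infty\Big\}.
$$

**Theorem 2.** *The following are equivalent.*

*(i) Condition* (U) *holds.*

*(ii) $\operatorname{Cap}(\partial\Omega\setminus R^\sharp)=0$.*

*(iii) If $\varphi\in W^{2,p}(\mathbb R^N)$ and $\varphi\le0$ q.e. on $R\cup\overline\Omega^{\,c}$, then $\varphi\le0$ q.e. on $\partial\Omega$.*

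*(iv) $\underline U=\overline U$.*

**Theorem 3.** *If $(E)$ is solvable, the pointwise infimum of its solutions is $\underline U$.*

**Corollary 4.** *The following statements hold for $(E)$ and for every $(P_f)$.*

*(a) If all boundary points are regular, there is exactly one solution, for every $q>1$.*

*(b) For subcritical $q$ (so for every $q$ if $N=2$) a solution exists. It is unique if and only if no open ball meets $\partial\Omega$ in a nonempty polar set.*

*(c) For every supercritical $q$ there is a bounded domain with $\partial\Omega=\partial(\overline\Omega^{\,c})$ that has a continuum of solutions.*

By (c), the restriction on $q$ in the uniqueness part of Theorem A of [AV] cannot be removed.

## 2. Preliminaries

### 2.1. Classical potential theory

We use the following facts; see [AG, Chapters 5–7].

* The set $\partial\Omega\setminus R$ is polar (Kellogg).
* Superharmonic functions are finely continuous. A Borel set that is thin at $y$ has Lebesgue density zero at $y$.
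* Polar sets are thin everywhere and are $\mathcal H^{N-1}$-null. They can be ignored in the maximum principle for bounded subharmonic functions on bounded open sets. Closed polar sets are removable for locally bounded superharmonic functions.
* A measure with locally bounded potential vanishes on polar sets. Every nonpolar Borel subset of a ball carries a nonzero compactly supported measure with bounded Green potential.

We will use this consequence:

**(N)** If $0\le v\in L^\infty(\mathbb R^N)$ and $\sigma=v^q-\Delta v\ge0$ in $\mathcal D'(\mathbb R^N)$, then $\sigma$ vanishes on polar sets.

Indeed, if $G$ is the Green operator of a ball, then $G\sigma-G[v^q]-v$ is harmonic there, so $G\sigma$ is locally bounded.

### 2.2. Bessel capacity

Let $J$ be the kernel of $(1-\Delta)^{-1}$, so that
$$\operatorname{Cap}(A)=\inf\{\|g\|_p^p:\ g\ge0,\ J*g\ge1\text{ on }A\}.$$
Let $\mathcal M(A)$ be the set of finite measures $\mu\ge0$ with compact support in $A$ and $J*\mu\in L^q$, that is $\mu\in W^{-2,q}$. A function in $W^{2,p}$ is identified with the limit of its ball averages, which exists and is finite q.e. The following facts are in [AH, Chapters 2, 3 and 6].

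**(C1)** $\operatorname{Cap}$ is countably subadditive and outer regular. Measures in $\mathcal M(\mathbb R^N)$ vanish on sets of zero capacity. If $K$ is compact and $\operatorname{Cap}(K)>0$, then $\mathcal M(K)\neq\{0\}$.

**(C2)** If $K_n$ are compact and $\operatorname{Cap}(K_n)\to0$, there are $\psi_n\in C_c^\infty$ with $0\le\psi_n\le1$, $\psi_n=1$ near $K_n$, and $\psi_n\to0$ in $W^{2,p}$.

**(C3)** If $0\le g\in L^p$, then $\psi=J*g\in W^{2,p}$ is lower semicontinuous, and q.e. point is a Lebesgue point of $\psi$. If $H$ is smooth and $H'$ has compact support, then $H(\psi)\in W^{2,p}_{loc}$ (Maz'ya's truncation theorem).

**(C4)** $\operatorname{Cap}(A\setminus A^\sharp)=0$ for every set $A$. If $\varphi\in W^{2,p}$ and $\varphi\le0$ q.e. on $A$, then $\varphi\le0$ q.e. on $A^\sharp$.

For $2p\le N$, (C4) consists of the Hedberg–Wolff Kellogg property and the q.e. fine continuity of quasicontinuous functions [AH, §§6.3–6.4]. For $2p>N$ it is trivial: $W^{2,p}$ functions are continuous, and only the empty set has capacity zero.

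### 2.3. The equation

Sub- and supersolutions, elliptic or parabolic, are nonnegative continuous functions satisfying the corresponding inequality in distributions. They obey the comparison principle on bounded open sets and cylinders. A maximum of two subsolutions is a subsolution. Sums of supersolutions, and their multiples by constants $\ge1$, are supersolutions.

Put $\alpha=2/(q-1)$. For $B=B(y,r)$ and a suitable $c=c(N,q)$, the function
$$P_B(x)=c\,r^\alpha(r^2-|x-y|^2)^{-\alpha}$$
is a supersolution in $B$ that blows up on $\partial B$. We write $P_r=P_{B(0,r)}$; then $P_r\to0$ locally uniformly as $r\to\infty$. Comparison gives the Keller–Osserman bound for any subsolution $s$ in an open set $O$:

$$
s(x)\le c\operatorname{dist}(x,\partial O)^{-\alpha}.\tag{2.1}
$$

Let $O_n\Subset O_{n+1}$ be smooth bounded open sets exhausting $O$. The maximal solution in $O$ is the decreasing limit of large solutions $W_n$ in $O_n$. For compact $K$, we denote by $U_K$ the maximal solution in $\mathbb R^N\setminus K$, with $U_\emptyset=0$. We write $\Omega_n$ for such an exhaustion of $\Omega$.

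If $s$ is a subsolution in $\Omega$, the solutions in $\Omega_n$ with boundary values $s$ increase to a solution $[s]\ge s$. It satisfies $[s]\le w$ for every supersolution $w\ge s$.

For $\mu\in\mathcal M(\mathbb R^N)$ there is a unique $0\le u_\mu\in L^q_{loc}(\mathbb R^N)$ with $-\Delta u_\mu+u_\mu^q=\mu$. It is the increasing limit of the solutions with zero boundary values on large balls [BP], and $\int u_\mu^q\le\mu(\mathbb R^N)$. It is a classical solution off $\operatorname{supp}\mu$.

We also use Brezis's comparison principle [B]: if $0\le u,v\in L^q_{loc}(\mathbb R^N)$ and $-\Delta u+u^q\le-\Delta v+v^q$ in $\mathcal D'(\mathbb R^N)$, then $u\le v$. Since $t^q$ is superadditive and convex, it implies that

$$
\mu\mapsto u_\mu\ \text{ is increasing, subadditive and concave.}\tag{2.2}
$$

Since $u_\mu$ is subharmonic off $\operatorname{supp}\mu$,

$$
u_\mu(x)^q\le c\operatorname{dist}(x,\operatorname{supp}\mu)^{-N}\mu(\mathbb R^N).\tag{2.3}
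$$

If $D\supset\operatorname{supp}\mu$ is an open ball with Green operator $G$, then $u_\mu-G\mu$ is subharmonic in $D$. So (2.1) gives

$$
u_\mu\le G\mu+c\operatorname{dist}(\operatorname{supp}\mu,\partial D)^{-\alpha}\quad\text{in }D.\tag{2.4}
$$

Finally, we use the test functions of Baras and Pierre [BP]. Let $\eta\in W^{2,p}_{loc}(\mathbb R^N)$ be constant outside a compact set, with $0\le\eta\le1$. The Gagliardo–Nirenberg inequality gives $\|\nabla\eta\|_{2p}^2\le c\|D^2\eta\|_p$. Hence $\eta^{2p}\in W^{2,p}_{loc}$, and $|\Delta(\eta^{2p})|\le c\,\eta^{2p-2}(|\Delta\eta|+|\nabla\eta|^2)$. Since $(2p-2)q=2p$, Hölder's inequality yields, for $u\ge0$ and any measurable set $X$,

$$
\int_X u\,|\Delta(\eta^{2p})|\le c\,\|D^2\eta\|_p\Big(\int_X u^q\eta^{2p}\Big)^{1/q}.\tag{2.5}
$$

### 2.4. Maximal solutions

The next three lemmas are essentially known.

**Lemma 1.** *Let $K\subset\partial\Omega$ be compact, and let $B$ be an open ball with $\overline B\cap\partial\Omega\subset K$. Then $\overline U\le U_K+P_B$ in $\Omega\cap B$.*

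*Proof.* Let $O_n$ exhaust $\mathbb R^N\setminus K$, with large solutions $W_n$. The set $O_n\cap\Omega\cap B$ has compact closure in $\Omega$, so $\overline U$ is bounded on it. Its boundary lies in $\partial O_n\cup\partial B$, where $W_n+P_B$ blows up. Hence $\overline U\le W_n+P_B$ on this set. Let $n\to\infty$. ∎

**Lemma 2.** *If $K_n\subset\partial\Omega$ are compact and $\operatorname{Cap}(K_n)\to0$, then $U_{K_n}\to0$ locally uniformly in $\Omega$.*

*Proof.* Put $U_n=U_{K_n}$ and $\eta_n=1-\psi_n$, with $\psi_n$ from (C2). For large $r$,
$$\int_{B(0,r)}U_n^q\eta_n^{2p}=\int_{B(0,r)}U_n\Delta(\eta_n^{2p})+\int_{\partial B(0,r)}\partial_rU_n .$$
The spherical mean of $U_n$ is nonnegative and tends to $0$ at infinity, by (2.1). So the last term is $\le0$ for some arbitrarily large values of $r$. By (2.5), $\int U_n^q\eta_n^{2p}\le c\|D^2\psi_n\|_p^p\to0$.

Now $\eta_n\to1$ in measure, and the $U_n$ are uniformly bounded on compact subsets of $\Omega$. Thus $U_n\to0$ in $L^1_{loc}(\Omega)$. By subharmonicity the convergence is locally uniform. ∎

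**Lemma 3.** *Let $V=\sup\{u_\mu:\mu\in\mathcal M(\partial\Omega)\}$. There is $A=A(N,q)\ge1$ such that $\overline U\le AV$ in $\Omega$. If $q$ is subcritical, then $\overline U$ is large.*

*Proof.* For supercritical $q$ we use the theorem of Marcus and Véron ([MV3, Theorem 2.4], proved in [MV4, §4.1]):
$$U_K=\sup\{u_\mu:\mu\in\mathcal M(K)\}\quad\text{in }\mathbb R^N\setminus K,\ \text{ for every compact }K.$$
Take $K=\partial\Omega\cap\overline{B(0,r)}$. Lemma 1 gives $\overline U\le V+P_r$ in $\Omega\cap B(0,r)$. Let $r\to\infty$.

For subcritical $q$, Dirac masses belong to $\mathcal M(\mathbb R^N)$. The function $v=u_{\delta_0}$ is radial by uniqueness, and positive by the strong maximum principle. By scaling, $r^{-\alpha}v((\cdot-a)/r)=u_{k\delta_a}$ with $k=r^{N-2-\alpha}$. Given $x\in\Omega$, let $a\in\partial\Omega$ be a nearest point and $r=|x-a|$. Then
$$\overline U(x)\ge V(x)\ge v(e_1)\operatorname{dist}(x,\partial\Omega)^{-\alpha}.$$
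Together with (2.1), this proves both claims. ∎

## 3. The supremum of the bounded solutions

**Lemma 4.** *There are Borel functions $b_k:\mathbb R^N\to[0,k]$, $k\in\mathbb N$, with the following properties.*

*(a) In $\Omega$, $b_k$ is the largest solution bounded by $k$. Hence $b_k\uparrow\underline U$, and $\underline U$ is a solution.*

*(b) $\nu_k=b_k^q-\Delta b_k$ is a nonnegative Radon measure on $\mathbb R^N$ that vanishes on $\Omega$ and on polar sets.*

*Moreover:*

*(c) $\underline U$ tends to $\infty$ at every point of $R$.*

*(d) If a supersolution $w$ in $\Omega$ tends to $\infty$ at every point of $R$, then $w\ge\underline U$.*

*Proof.* Let $b_{k,n}$ be the solution in $\Omega_n$ with boundary value $k$, extended by $k$ to $\mathbb R^N$. Since $b_{k,n}\le k$, its outer normal derivative on $\partial\Omega_n$ is nonnegative. So $\Delta b_{k,n}\le b_{k,n}^q$ in $\mathcal D'(\mathbb R^N)$. By comparison, $b_{k,n}$ decreases in $n$ and dominates every solution in $\Omega$ bounded by $k$. Put $b_k=\lim_nb_{k,n}$. Then (a) follows from (2.1) and interior estimates, and (b) follows from (N).

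(c) The functions $b_{k,n}-k^q|x|^2/(2N)$ are superharmonic in $\mathbb R^N$ and decrease in $n$. By the fundamental convergence theorem [AG, §5.7], the lower semicontinuous regularization of their limit is superharmonic and equals the limit off a polar set. So the regularization $\hat b_k\le b_k$ is finely continuous, and equals $k$ on $F$ minus a polar set. The latter set is not thin at $y\in R$, so $\hat b_k(y)=k$. Therefore $\liminf_{x\to y}\underline U(x)\ge k$ for every $k$.

(d) The function $(b_k-w-P_r)_+$ is bounded and subharmonic in $\Omega\cap B(0,r)$. It tends to $0$ at all boundary points outside the polar set $\partial\Omega\setminus R$, so it vanishes. Let $r\to\infty$ and then $k\to\infty$. ∎

The next proof uses a convexity device of Marcus and Véron [MV2].

**Lemma 5.** *If $u_\mu\le\underline U$ in $\Omega$ for every $\mu\in\mathcal M(\partial\Omega)$, then $\underline U=\overline U$.*

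*Proof.* By Lemma 3, $\overline U\le A\underline U$. Put $\theta=1/(2A)$ and $w=\underline U-\theta(\overline U-\underline U)$, so that $w\ge\underline U/2$. Since $\underline U=(w+\theta\overline U)/(1+\theta)$, convexity gives
$$\Delta w=(1+\theta)\underline U^q-\theta\overline U^q\le w^q.$$
By Lemma 4(c) and (d), $w\ge\underline U$. This means $\overline U\le\underline U$. ∎

## 4. Proof of Theorem 2

If (U) holds, then $R^\sharp=(\partial\Omega)^\sharp$. So the implications (i)⇒(ii)⇒(iii) follow from (C4).

### (iii)⇒(iv)

Fix $\mu\in\mathcal M(\partial\Omega)$. By Lemma 5 it suffices to prove that $u_\mu\le\underline U$.

Choose open balls $D'\Subset D$ with $\operatorname{supp}\mu\subset D'$, and let $G$ be the Green operator of $D$. For a measure $\nu\ge0$ with compact support in $D$, comparison of the kernels shows that $J*\nu\in L^q$ if and only if $G\nu\in L^q(D)$. Let $\mathcal B\subset\mathcal M(F)$ be the convex cone of finite measures $\nu\geq 0$ with compact support in $F\cap D'$ and $G\nu$ bounded.

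*Step 1: $G\mu$ lies in the $L^q(D)$-closure of $G\mathcal B$.*

Suppose not. By the Hahn–Banach theorem there is $g\in L^p(D)$ with

$$
\int_Dg\,G\nu\le0\quad\text{for all }\nu\in\mathcal B,\qquad\int_Dg\,G\mu>0.\tag{4.1}
$$

The functions $h_\pm=G[g_\pm]$ are superharmonic and belong to $W^{2,p}(D)$. Ball averages of a superharmonic function converge to its value at every point. So $h_\pm$ are the representatives fixed in §2.2, and they are finite q.e. By Fubini's theorem,
$$\int h_\pm\,d\nu=\int_Dg_\pm\,G\nu<\infty\quad\text{for }\nu\in\mathcal B\cup\{\mu\}.$$

The set $Y=\{x\in D':h_+(x)>h_-(x)\}$ is Borel, and it is open in the classical fine topology. The set $Y\cap F$ is polar. Otherwise it would carry a nonzero $\nu\in\mathcal B$, and $\int_D g\,G\nu=\int(h_+-h_-)\,d\nu>0$ would contradict (4.1).

Since $F\subset(Y\cap F)\cup(\mathbb R^N\setminus Y)$, the set $F$ is thin at every point of $Y$. Thus $Y$ is disjoint from $R\cup\overline\Omega^{\,c}$.

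Take $0\le\chi\in C_c^\infty(D')$ with $\chi=1$ on $\operatorname{supp}\mu$, and put $\varphi=\chi(h_+-h_-)\in W^{2,p}(\mathbb R^N)$. Then $\varphi\le0$ q.e. on $R\cup\overline\Omega^{\,c}$. By (iii), $\varphi\le0$ q.e. on $\partial\Omega$, and hence $\mu$-a.e. So $\int_Dg\,G\mu=\int\varphi\,d\mu\le0$, contradicting (4.1).

*Step 2: passage to the limit.*

Choose $\sigma_n\in\mathcal B$ with $G\sigma_n\to G\mu$ in $L^q(D)$. Then $\sigma_n\to\mu$ in $\mathcal D'(\mathbb R^N)$, and the masses of the $\sigma_n$ are bounded. Put $v_n=u_{\sigma_n}$. By (2.4) and (2.1), with $c$ independent of $n$,
$$v_n\le G\sigma_n+c\ \text{ in }D,\qquad v_n\le c\ \text{ outside }D.$$
Each $v_n$ is therefore a bounded solution in $\Omega$, so $v_n\le\underline U$ there.

The same bounds show that $(v_n^q)$ is locally equi-integrable. The measures $\Delta v_n=v_n^q-\sigma_n$ have locally bounded masses, so a subsequence of $(v_n)$ converges in $L^1_{loc}$ and a.e. By Vitali's theorem it converges in $L^q_{loc}$. The limit solves $-\Delta v+v^q=\mu$ in $\mathbb R^N$, so it equals $u_\mu$. Hence $u_\mu\le\underline U$ in $\Omega$.

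### (iv)⇒(i)

Suppose that $\operatorname{Cap}(R\cap B)<\operatorname{Cap}(\partial\Omega\cap B)$ for some open ball $B$. We construct $\zeta\ge0$ such that

$$
\int_\Omega\underline U^q\zeta<\infty=\int_\Omega\overline U^q\zeta.\tag{4.2}
$$

*Step 1: the test function.*

Choose $g\ge0$ and $0<a<a'<1$ such that $\psi=J*g\ge1$ on $R\cap B$ and $a^{-p}\|g\|_p^p<\operatorname{Cap}(\partial\Omega\cap B)$. Since $\operatorname{Cap}(\{\psi>a\})\le a^{-p}\|g\|_p^p$, the $\sigma$-compact set $\partial\Omega\cap B\cap\{\psi\le a\}$ has positive capacity. By (C1) it contains a compact set $K$ carrying a nonzero $\mu\in\mathcal M(K)$.

Take a smooth $H:\mathbb R\to[0,1]$ with $H=1$ on $(-\infty,a]$ and $H=0$ on $[a',\infty)$. Take $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ on $K$. By (C3), $\chi H(\psi)\in W^{2,p}(\mathbb R^N)$. This function vanishes outside the compact set $S=\operatorname{supp}\chi\cap\{\psi\le a'\}$, which is disjoint from $R$. So $Z=S\cap\partial\Omega$ is a compact polar set, and it contains $K$. Put
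$$\eta=\mathbf 1_\Omega\,\chi H(\psi),\qquad\zeta=\eta^{2p}.$$

Near each point outside $Z$, the function $\eta$ coincides either with $\chi H(\psi)$ or with $0$. Thus $\eta\in W^{2,p}(\mathbb R^N\setminus Z)$. Since $\mathcal H^{N-1}(Z)=0$, almost every line parallel to a coordinate axis misses $Z$. The characterization of $W^{1,p}$ by absolute continuity on lines, applied to $\eta$ and to $\nabla\eta$, gives $\eta\in W^{2,p}(\mathbb R^N)$. Hence $\zeta\in W^{2,p}(\mathbb R^N)$, and its support is a compact subset of $\Omega\cup Z$.

Let $\zeta_\delta$, $0<\delta<1$, be the standard mollifications of $\zeta$. They take values in $[0,1]$ and are supported in a fixed compact set. As $\delta\to0$ they converge to $\zeta$ in $W^{2,p}$ and a.e. Moreover,

$$
\zeta_\delta\to0\ \text{ everywhere on }F\setminus Z,\qquad\zeta_\delta\to1\ \text{ q.e. on }K.\tag{4.3}
$$

The first limit holds because $F\setminus Z$ misses $\operatorname{supp}\zeta$. For the second, let $y\in K$ be a Lebesgue point of $\psi$. Then $y$ is a Lebesgue point of $\chi H(\psi)$, with value $1$. Also $F$ is thin at $y$, so $\Omega$ has density $1$ at $y$. Hence $\zeta_\delta(y)\to1$.

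*Step 2: the first integral in (4.2) is finite.*

By Lemma 4(b),
$$\int b_k^q\zeta_\delta-\int b_k\Delta\zeta_\delta=\int\zeta_\delta\,d\nu_k,$$
and $\nu_k$ is concentrated on $F\setminus Z$. By (4.3) and dominated convergence, $\int b_k^q\zeta=\int b_k\Delta\zeta$. Then (2.5) gives $\int b_k^q\zeta\le c\|D^2\eta\|_p^p$. Let $k\to\infty$.

*Step 3: the second integral in (4.2) is infinite.*

Call it $I$. Test the equation of $u_{k\mu}$ with $\zeta_\delta$ and let $\delta\to0$. We have $u_{k\mu}\le\overline U$ in $\Omega$ and $\zeta=0$ off $\Omega$. So (4.3) and (2.5) give
$$k\mu(K)=\int u_{k\mu}^q\zeta-\int u_{k\mu}\Delta\zeta\le I+c\|D^2\eta\|_p\,I^{1/q}.$$
Since $k$ is arbitrary, $I=\infty$. This proves (4.2), so $\underline U\ne\overline U$. ∎

## 5. Proof of Theorem 3

The solution $\underline U$ need not blow up at irregular points. We repair this by adding arbitrarily small solutions. The main tool is Lemma 7, a nonlinear counterpart of Evans's theorem on polar sets.

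In the next two lemmas $K$ is a nonempty compact polar set. For $\mu\in\mathcal M(K)$ and $y\in K$ put
$$u_\mu^*(y)=\liminf_{x\to y,\ x\notin K}u_\mu(x)\in[0,\infty].$$
This function is lower semicontinuous on $K$. By (2.2) it is concave in $\mu$.

**Lemma 6.** *$u_\mu^*=\infty$ holds $\mu$-almost everywhere.*

*Proof.* Fix $M>0$ and suppose that the compact set $L=\{y\in K:u_\mu^*(y)\le M\}$ is nonempty. Put $\sigma=\mu|_L$ and $v=u_\sigma\le u_\mu$. We show that $v$ is bounded off $L$. Then (N) gives $\mu(L)=\sigma(L)=0$, which proves the lemma.

Put $T=4^N(M+1)+1$. Let $x\notin L$, let $y\in L$ be a nearest point, and let $r=|x-y|$. If $r\ge T^{-q/2}$, then (2.1) bounds $v(x)$. So assume $r<T^{-q/2}$.

By Kato's inequality, $\Delta\min(v,T)\le T^q$ off $L$. Hence
$$h=\min(v,T)-T^q|\cdot-y|^2/(2N)$$
is superharmonic off $L$. It is locally bounded, so it extends superharmonically across the polar set $L$. By lower semicontinuity, $h(y)\le u_\mu^*(y)\le M$. Thus the average of $\min(v,T)$ over $B(y,2r)$ is at most $M+T^qr^2\le M+1$.

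Its average over $B(x,r/2)\subset B(y,2r)$ is then at most $4^N(M+1)<T$. So $\inf_{B(x,r/2)}v<T$. In $B(x,3r/4)$ we have $\Delta v=v^{q-1}v$, with $0\le v^{q-1}\le cr^{-2}$ by (2.1). Harnack's inequality gives $v(x)\le c(N,q)\,T$. ∎

**Lemma 7.** *For all $M,\varepsilon>0$ there is $\mu\in\mathcal M(K)$ with*
$$\mu(K)\le\varepsilon,\qquad\operatorname{Cap}(\{y\in K:u_\mu^*(y)\le M\})\le\varepsilon.$$

*Proof.* Let $\mathcal F$ be the family of functions $h=u_\mu^*+J*g$ on $K$, where
$$\mu\in\mathcal M(K),\quad\mu(K)\le\varepsilon,\quad g\ge0,\quad\|g\|_p^p\le\varepsilon.$$
It suffices to find $h\in\mathcal F$ with $h>M+1$ on $K$, because then $J*g\ge1$ on $\{u_\mu^*\le M\}$.

Suppose there is no such $h$. The set
$$\mathcal A=\{\varphi\in C(K):\varphi\le h\text{ for some }h\in\mathcal F\}$$
is convex, because $u_\mu^*$ is concave in $\mu$. It is disjoint from the open convex set $\{\varphi\in C(K):\min_K\varphi>M+1\}$. A nonzero functional separating the two sets is bounded below on the second, so it is positive. After normalization we obtain a probability measure $\nu$ on $K$ with $\int\varphi\,d\nu\le M+1$ for all $\varphi\in\mathcal A$.

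Each $h\in\mathcal F$ is nonnegative and lower semicontinuous, so it is an increasing limit of continuous functions. Therefore
$$\int h\,d\nu\le M+1\quad\text{for all }h\in\mathcal F.$$
Taking $\mu=0$ and varying $g$ gives $\varepsilon^{1/p}\|J*\nu\|_q\le M+1$. So $\nu\in\mathcal M(K)$. We may now take $\mu=\varepsilon\nu$ and $g=0$. This gives $\int u^*_{\varepsilon\nu}\,d\nu\le M+1$, contradicting Lemma 6. ∎

*Proof of Theorem 3.* Every large solution dominates $\underline U$, by Lemma 4(d). Fix $x_0\in\Omega$ and $\varepsilon>0$; we may assume $x_0\in\Omega_1$. We construct a large solution $u$ with $u(x_0)\le\underline U(x_0)+\varepsilon$.

For $j\ge1$ let
$$K_j=\Big\{y\in\partial\Omega:\ |y|\le j,\ \liminf_{\Omega\ni x\to y}\underline U(x)\le j\Big\}.$$
This set is compact. It misses $R$ by Lemma 4(c), so it is polar.

Lemma 7 provides $\mu_j\in\mathcal M(K_j)$ such that both its mass and the capacity of the compact set $L_j=\{y\in K_j:u_{\mu_j}^*(y)\le j\}$ are as small as we wish. By outer regularity, $L_j$ has a compact neighbourhood $E_j$ relative to $\partial\Omega$ whose capacity is also as small as we wish. (Take $\mu_j=0$ if $K_j=\emptyset$, and $E_j=\emptyset$ if $L_j=\emptyset$.) By (2.3) and Lemma 2 we can arrange that

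$$
u_{\mu_j}+U_{E_j}\le2^{-j}\varepsilon\quad\text{in }\Omega_j.\tag{5.1}
$$

Since $(E)$ is solvable, $\overline U$ is large. Lemma 1, applied to a small ball centred at $y\in L_j$, shows that $U_{E_j}(x)\to\infty$ as $\Omega\ni x\to y$. At points of $K_j\setminus L_j$ we have $u_{\mu_j}^*>j$. Hence

$$
\liminf_{\Omega\ni x\to y}\max(u_{\mu_j},U_{E_j})(x)\ge j\quad\text{for all }y\in K_j.\tag{5.2}
$$

In $\Omega$ define
$$s=\sup_j\max(\underline U,u_{\mu_j},U_{E_j}),\qquad w=\underline U+\sum_j(u_{\mu_j}+U_{E_j}).$$
By (5.1), the finite maxima and the partial sums converge locally uniformly. So $s$ is a subsolution, $w$ is a supersolution, and the solution $u=[s]$ satisfies $s\le u\le w$. In particular $u(x_0)\le\underline U(x_0)+\varepsilon$.

Let $y\in\partial\Omega$. Either $\underline U$ tends to $\infty$ at $y$, or $y\in K_j$ for all large $j$ and (5.2) applies. In both cases $s$ tends to $\infty$ at $y$. So $u$ is large. ∎

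### Proof of Theorem 1(b) and (c) for $(E)$

Every large solution lies between $\underline U$ and $\overline U$. So (b) follows from Theorem 2.

Suppose that (U) fails and $(E)$ is solvable. By Theorem 2 and Lemma 5, there are $\mu\in\mathcal M(\partial\Omega)$ and $x_0\in\Omega$ with $u_\mu(x_0)>\underline U(x_0)$. By Theorem 3, some large solution $u$ satisfies $u(x_0)<u_\mu(x_0)$.

For $0\le\lambda\le1$, the function $w_\lambda=[\max(u,u_{\lambda\mu})]$ is a large solution. If $\lambda<\lambda'$, then by (2.2) the supersolution $w_\lambda+u_{(\lambda'-\lambda)\mu}$ dominates $\max(u,u_{\lambda'\mu})$. Hence
$$w_\lambda\le w_{\lambda'}\le w_\lambda+u_{(\lambda'-\lambda)\mu}.$$
By (2.3), $\lambda\mapsto w_\lambda(x_0)$ is continuous. Since $w_0=u$ and $w_1\ge u_\mu$, it takes every value in $[u(x_0),u_\mu(x_0)]$. ∎

## 6. The parabolic problem

Let $\Phi(t)=((q-1)t)^{-1/(q-1)}$, which solves $\Phi'+\Phi^q=0$ and blows up at $t=0$. For infinite initial data, bounds similar to the next ones appear in [V2].

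**Lemma 8.** *Every solution $u$ of $(P_f)$ satisfies*
$$\underline U(x)-\Phi(t)\le u(x,t)\le\overline U(x)+\Phi(t)\quad\text{in }Q.$$
*In particular, if $(P_f)$ is solvable, then $\overline U$ is large.*

*Proof.* Let $W_n$ be a large solution in $\Omega_n$ and let $\tau>0$. Comparison in $\Omega_n\times(0,T)$ gives $u(x,t+\tau)\le W_n(x)+\Phi(t)$. Letting $\tau\to0$ and $n\to\infty$ gives the upper bound.

The supersolution $u+\Phi+P_r$ tends to $\infty$ on the whole parabolic boundary of $(\Omega\cap B(0,r))\times(0,T)$. So it dominates $b_k$. Letting $r,k\to\infty$ gives the lower bound. ∎

**Lemma 9.** *For every solution $w$ of $(E)$ there is a solution $u$ of $(P_f)$ with $|u(x,t)-w(x)|\le\Phi(t)$ in $Q$.*

*Proof.* Choose $0\le f_n\in C(\overline{\Omega}_n)$ with $f_n=w$ on $\partial\Omega_n$ and $\|f_n-f\|_{L^1(\Omega_n)}\le1/n$. Let $u_n$ solve the parabolic equation in $\Omega_n\times(0,\infty)$ with initial value $f_n$ and lateral value $w$. Comparison gives $u_n\le w+\Phi$ and $w\le u_n+\Phi$. By interior estimates, a subsequence converges locally uniformly in $Q$ to a solution $u$ with $|u-w|\le\Phi$. This bound implies the lateral blow-up.

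It remains to check the initial value. Let $\eta\in C_c^\infty(\Omega)$ with $0\le\eta\le1$, and let $n>m$, with $m$ so large that $\operatorname{supp}\eta\subset\Omega_m$. By Kato's inequality, $z=|u_n-u_m|$ satisfies $\partial_tz-\Delta z+z^q\le0$. Testing with $\eta^{2p}$ and using (2.5) and Young's inequality, we get
$$\int|u_n-u_m|(\cdot,t)\,\eta^{2p}\le\frac1n+\frac1m+c_\eta t.$$
Let $n\to\infty$ along the subsequence, and then let $t\to0$. This gives $\limsup_{t\to0}\int|u(\cdot,t)-f|\,\eta^{2p}\le2/m$, and $m$ is arbitrarily large. ∎

Lemmas 8 and 9 prove Theorem 1(a). In Lemma 9, $u(\cdot,t)\to w$ as $t\to\infty$, so distinct solutions of $(E)$ give distinct solutions of $(P_f)$. This proves Theorem 1(c) for $(P_f)$.

### Proof of Theorem 1(b) for $(P_f)$

The time shift in Step 2, and the use of convexity to remove the initial data in Step 3, adapt ideas from [AV].

Assume (U), and let $u,v$ solve $(P_f)$. By Theorem 2 and Lemma 8, $U:=\underline U=\overline U$ is large and $v\ge U-\Phi$. Let $\mathcal S$ be the set of parabolic subsolutions $s$ in $Q$ with $s(\cdot,t)\to0$ in $L^1_{loc}(\Omega)$ as $t\to0$.

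*Step 1: every $s\in\mathcal S$ satisfies $s\le U$.*

Extended by $0$ for $t\le0$, the function $s$ is a distributional subsolution of the heat equation in $\Omega\times\mathbb R$. The local $L^1$–$L^\infty$ estimate for such functions shows that $s(\cdot,t)\to0$ locally uniformly in $\Omega$. Comparison then gives $s\le W_n$ in $\Omega_n\times(0,\infty)$. Let $n\to\infty$.

*Step 2: every $s\in\mathcal S$ satisfies $s\le v$.*

Fix $\varepsilon,\tau>0$ and put $m=(1+\varepsilon)\Phi(\tau)/\varepsilon$. If $U(x)\ge m$, then for all $t>0$,
$$(1+\varepsilon)v(x,t+\tau)\ge(1+\varepsilon)(U(x)-\Phi(\tau))\ge U(x)\ge s(x,t).$$
Since $U$ is large, the open set $O=\{x\in\Omega:U(x)<m,\ |x|<r\}$ has compact closure in $\Omega$. At each point of $\partial O$, either $U=m$ or $|x|=r$. Comparison in $O\times(0,T)$ gives
$$s(x,t)\le(1+\varepsilon)v(x,t+\tau)+P_r(x).$$
So this inequality holds for all $x\in\Omega\cap B(0,r)$ and $t>0$. Let $r\to\infty$, and then let $\varepsilon,\tau\to0$.

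*Step 3: conclusion.*

Put $z=(u-v)_+$. Then $z(\cdot,t)\to0$ in $L^1_{loc}(\Omega)$, and Kato's inequality gives
$$(\partial_t-\Delta)z\le-\big((v+z)^q-v^q\big).$$
Let $s\in\mathcal S$. Since $s\le v$, convexity gives $(v+z)^q-v^q\ge(s+z)^q-s^q$. Hence $(\partial_t-\Delta)(s+z)\le-(s+z)^q$, so $s+z\in\mathcal S$.

Starting from $s=0$, we find that $nz\in\mathcal S$ for every $n$. By Step 2, $nz\le v$ for every $n$, so $z=0$. Thus $u\le v$, and by symmetry $u=v$. This completes the proof of Theorem 1. ∎

## 7. Proof of Corollary 4

**(a)** If $R=\partial\Omega$, then (U) is trivial, and $\underline U$ is large by Lemma 4(c). Apply Theorem 1.

**(b)** Existence follows from Lemma 3 and Theorem 1(a). By Theorem 1 and condition (ii) of Theorem 2, uniqueness holds if and only if $R$ is dense in $\partial\Omega$.

Let $B$ be an open ball meeting $\partial\Omega$. If $B\cap\partial\Omega$ is not polar, it contains a regular point by Kellogg's theorem. If it is polar, then $B\setminus\partial\Omega$ is connected and meets $\Omega$, so it lies in $\Omega$. Then $F\cap B$ is polar and $R\cap B=\emptyset$. This proves (b).

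**(c)** Here $N\ge3$ and $2p\le N$, so the capacity of a ball tends to $0$ with its radius. Let $K=\{x:|x|=1,\ x_N=0\}$, and let $\sigma$ be its $(N-2)$-dimensional surface measure. Let $G$ be the Green operator of $B(0,3)$.

Near $K$, the potential $G\sigma$ is comparable to $\log(1/\operatorname{dist}(\cdot,K))$. So $K$ is polar, and $G\sigma\in L^r$ for every $r<\infty$. In particular $\sigma\in\mathcal M(K)$ and $\operatorname{Cap}(K)>0$. By (2.4), $G[u_\sigma^q]$ is bounded. Hence $u_\sigma\ge G\sigma-G[u_\sigma^q]$ tends to $\infty$ at every point of $K$.

Choose distinct points $x_j\in B(0,2)\setminus K$ whose set of accumulation points is $K$, and put $d_j=\operatorname{dist}(x_j,K)$. Choose $r_j>0$ so small that the closed balls $B_j=\overline{B(x_j,r_j)}$ are disjoint, lie in $B(0,2)\setminus K$, and satisfy
$$\sum_j\operatorname{Cap}(B_j)<\operatorname{Cap}(K),\qquad\sum_j(r_j/d_j)^{N-2}<1.$$
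Then $\Omega=B(0,3)\setminus(K\cup\bigcup_jB_j)$ is a bounded domain, and
$$\partial\Omega=\partial B(0,3)\cup K\cup\bigcup_j\partial B_j=\partial(\overline\Omega^{\,c}).$$

The superharmonic function $\sum_j\min\{1,(r_j/|x-x_j|)^{N-2}\}$ is $\ge1$ on $\bigcup_jB_j$ and $<1$ on $K$. As $K$ is polar, $F$ is therefore thin at every point of $K$. All other boundary points are regular, so $R=\partial\Omega\setminus K$.

It follows that $\overline U\ge\max(\underline U,u_\sigma)$ is large. On the other hand,
$$\operatorname{Cap}(R\cap B(0,2))\le\sum_j\operatorname{Cap}(B_j)<\operatorname{Cap}(K)\le\operatorname{Cap}(\partial\Omega\cap B(0,2)).$$
So (U) fails, and Theorem 1(c) applies. ∎

**Remark.** Both uniqueness theorems of [AV] follow from condition (iii) of Theorem 2. If $q$ is subcritical and $\partial\Omega=\partial(\overline\Omega^{\,c})$, then (iii) holds because $\varphi$ is continuous.

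If $\Omega$ is locally the region below a continuous graph, then locally there is a vector $e$ such that $y+\tau e\in\overline\Omega^{\,c}$ for $y\in\partial\Omega$ and small $\tau>0$. As $\tau\to0$, the translates $\varphi(\cdot+\tau e)$ converge to $\varphi$ in $W^{2,p}$, and hence q.e. along a subsequence. So (iii) holds again.
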